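\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\im}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\av}[2]{[\![#1]\!]_{#2}}

\begin{document}

\title{Large energy stabilization for the radial cubic Klein--Gordon equation with a Coulomb potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove radiation damping for large solutions of the defocusing cubic Klein--Gordon equation in $\R^3$ with potential $-\alpha/|x|$. Given any $M$, if $\alpha$ is small then all real radial solutions with energy at most $M/\alpha$ decay locally. The linear equation has infinitely many bound states, and at these energies their interaction is not perturbative. We assume no Fermi Golden Rule: it follows from the singularity of the potential. The proof builds on the virial method of Cuccagna, Maeda and Scrobogna \cite{CMS}.
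\end{abstract}

\section{Introduction}

Let $0<\alpha\le1/2$. We consider real valued radial solutions of the nonlinear Klein--Gordon equation
\begin{equation}\label{NLKG}
u_{tt}-\Delta u+u-\frac{\alpha}{|x|}u+u^3=0,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
It is globally well posed for $(u,u_t)\in H^1\times L^2$, and it conserves the energy
\[
\mathcal E(u)=\int_{\R^3}\Big(\frac12\Big(u_t^2+|\nabla u|^2+u^2-\frac\alpha{|x|}u^2\Big)+\frac14u^4\Big)dx .
\]
The operator $-\Delta+1-\alpha/|x|$ has the eigenvalues $1-\alpha^2/(4n^2)$, $n\ge1$, which accumulate at the edge of the continuous spectrum $[1,\infty)$. Hence the linear equation has an infinite dimensional space of radial solutions which do not decay. Our main result shows that the nonlinearity destroys them, also at large energy.

\begin{theorem}\label{thm:main}
For any $M>0$ there exists $\alpha_0>0$ with the following property. Let $0<\alpha\le\alpha_0$ and let $u$ be a real radial solution of \eqref{NLKG} with $\mathcal E(u)\le M/\alpha$. Then, for any $R>0$, the local energy $\mathcal E_R(t)=\int_{|x|<R}(u_t^2+|\nabla u|^2+u^2)\,dx$ satisfies
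\begin{equation}\label{eq:main1}
\int_\R\mathcal E_R(t)^3\,dt<\infty\qquad\text{and}\qquad\lim_{t\to\pm\infty}\mathcal E_R(t)=0 .
\end{equation}
Moreover, there are finite energy solutions $u_\pm$ of the linear equation, with data in the continuous spectral subspace, such that
\begin{equation}\label{eq:main2}
\lim_{t\to\pm\infty}\|\nabla(u(t)-u_\pm(t))\|_{L^2(\R^3)}=0 .
\end{equation}
\end{theorem}

In particular there are no nonzero periodic or almost periodic radial solutions with $\mathcal E(u)\le M/\alpha$. The scale $1/\alpha$ is the natural one for the problem. Indeed, $\alpha\operatorname{Re}(e^{-\im t}\Phi(\alpha^2t,\alpha x))$ solves \eqref{NLKG} approximately if
\begin{equation}\label{NLS}
\im\Phi_t=-\frac12\Delta\Phi-\frac1{2|x|}\Phi+\frac38|\Phi|^2\Phi ,
\end{equation}
and its energy is about $\|\Phi\|_{L^2}^2/(2\alpha)$. So Theorem \ref{thm:main} covers solutions of \eqref{NLS} of any size. These include standing waves, which do not decay.

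The instability of bound states through the nonlinear Fermi Golden Rule (FGR) goes back to Sigal \cite{Sigal}. Soffer and Weinstein \cite{SW} proved decay for the cubic Klein--Gordon equation with one eigenvalue. Bambusi and Cuccagna \cite{BC} treated finitely many eigenvalues in the energy space, and Lei, Liu and Yang \cite{LLY} obtained the rates. See \cite{LP} for quadratic nonlinearities and \cite{KM,CMS,CDKP} for dimension 1. All these papers deal with small solutions, finitely many eigenvalues and rapidly decaying potentials, and their general theorems take an FGR condition as a hypothesis.

For large solutions, decay is classical when there is no potential \cite{MS,GV}. In the presence of bound states, global attraction is known for nonlinearities concentrated at a point or of mean field type \cite{KK1,KK2}. For nonlinearities like $u^3$ there are decomposition theorems for related equations, see \cite{Tao,LS,Soffer}, which leave a weakly localized part undetermined. We know of no earlier result showing that the bound states of a Klein--Gordon equation with nonlinearity $u^3$ are damped for large data.

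We take from Cuccagna, Maeda and Scrobogna \cite{CMS}, who build on Kowalczyk and Martel \cite{KM}, the following scheme. One subtracts a profile whose resonant output is a localized source. One controls this source by pairing the remainder with a truncated generalized eigenfunction. One closes the argument with virial estimates, one of them applied to a regularized derivative, as in \cite{KMM}. In \cite{CMS} the profile is the refined profile of \cite{CM}, a polynomial in finitely many small amplitudes. No such expansion exists here, and we use instead a smooth spectral cutoff of the solution.

The damping comes from the cusp which the Coulomb singularity forces on the solution, see Kato \cite{Kato}. Because of it, the leading part of the radiation at frequency $3$ is a nonzero multiple of the cube of the amplitude at $x=0$, whatever the shape of the solution. An incoming virial estimate then shows that this single amplitude controls all the bound states. This is a nonlinear and time localized form of the classical identity between $|\psi(0)|^2$ and the mean force.

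\begin{remark}
We do not remove the radial symmetry or the dependence of $\alpha_0$ on $M$. We also do not prove \eqref{eq:main2} for the $L^2$ norm, since our estimates allow some mass to drift to higher and higher bound states.
\end{remark}

\subsection{Rescaling and notation}

Set $v(t,r)=(r/\alpha)\,u(t/\alpha^2,r/\alpha)$ for $r>0$. Then $v(t,0)=0$ and
\begin{equation}\label{eq:v}
\alpha^2v_{tt}+\alpha^{-2}v+Hv=-N(v),\qquad H=-\partial_r^2-\frac1r,\qquad N(v)=\frac{v^3}{r^2}.
\end{equation}
The operator $H$ does not depend on $\alpha$. It is self-adjoint on $H^2\cap H_0^1(0,\infty)$, as is $H_0=-\partial_r^2$. By conservation of energy,
\begin{equation}\label{eq:mass}
\sup_t\int_0^\infty\mu[v]\,dr\le CM,\qquad\text{where }\mu[y]:=y^2+\alpha^2y_r^2+\alpha^4y_t^2 .
\end{equation}

\begin{notation}
The implicit constant in $\lesssim$ may depend on $M$ and on indices of norms, but never on $\alpha$ or on the solution. Further dependence is shown by a subscript. We write $\|y\|_{L^2_s}=\|\la r\ra^sy\|_{L^2}$, define $H^n_s$ similarly, and set $\la y_1,y_2\ra=\int_0^\infty y_1y_2\,dr$. We fix an even smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$ and $x\chi'(x)\le0$, and set $\chi_A=\chi(\cdot/A)$.
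\end{notation}

For $k>0$ let $\psi_k$ solve $H\psi_k=k^2\psi_k$ with $\psi_k(0)=0$ and $\psi_k'(0)=1$. The function $\psi_k'^2+(k^2+1/r)\psi_k^2$ has derivative $-\psi_k^2/r^2$, so
\begin{equation}\label{eq:psi}
|\psi_k'|\le1,\qquad|\psi_k|\le\min(r,1/k).
\end{equation}
We use the classical Coulomb eigenfunction expansion \cite[Ch.\ IV]{Tit}. The eigenvalues of $H$ are $-1/(4n^2)$. The map $y\mapsto\la y,\psi_k\ra$ vanishes on the eigenfunctions, and it is unitary from their orthogonal complement onto
\begin{equation}\label{eq:exp}
L^2\big((0,\infty),\ 2k(1-e^{-\pi/k})^{-1}dk\big),
\end{equation}
where it turns $H$ into multiplication by $k^2$.

Finally, set $P_k=\chi(\max(H,0)/k^2)$, $\Pi_k=1-P_k$ and
\[
v=b_k+\zeta_k,\qquad b_k=P_kv,\qquad\zeta_k=\Pi_kv .
\]
The profile $b_k$ contains all the bound states. We let $\K=\{32^j:j\in\mathbb Z\}$.

\section{Main estimates and proof of Theorem \ref{thm:main}}

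By time reversal it suffices to consider $t\to+\infty$. We first show that the solution is eventually bounded near the origin, uniformly in $\alpha$. Notice that \eqref{eq:mass} only gives $\|v_r\|_{L^2}\lesssim1/\alpha$.

\begin{proposition}[Outgoing virial estimate]\label{prop:out}
If $\alpha$ is small in terms of $M$, then $\limsup_{t\to+\infty}\|v(t)\|_{H^1_{-1/2}}\lesssim1$.
\end{proposition}

By this and \eqref{eq:mass} we can fix $T_0$ such that
\begin{equation}\label{eq:sup}
\|v(t)\|_{H^1_{-1/2}}\lesssim1\quad\text{and}\quad v(t,r)^2\lesssim\min(r,r^{1/2})\qquad\text{for }t\ge T_0 .
\end{equation}
Let $I=[T_0,T]$ with $T\ge T_0+2$. We denote by $C_*$ constants which may depend on $\alpha$, on the solution and on parameters such as $k$, but \emph{not on $T$}. Let $\|\cdot\|_I$ be the norm of $L^2(I)$, let $\Y=L^2(I,L^2_{3/4})$, and set
\[
e(t)^2=\int_0^\infty\la r\ra^{-10}\mu[v]\,dr,\qquad\A=\|e\|_{L^6(I)},\qquad S(k)=\|\Pi_kN(v)\|_\Y .
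\]
For a large parameter $D\in\K$, the amplitude at the origin is $a(t)=\partial_rb_D(t,0)$.

\begin{proposition}[Radiation estimate]\label{prop:rad}
For $k\in\K$ we have $S(k)\lesssim k^{-C}\A^3+C_*$ if $k\le1$, and $S(k)\lesssim k^{-5/2}\A^3+C_*$ if $k\ge1$.
\end{proposition}

\begin{proposition}[FGR estimate]\label{prop:FGR}
If $\alpha$ is small in terms of $M$ and $D$, then
\[
\|a\|_{L^6(I)}^3\lesssim(D^{-1/4}+C_D\alpha^{1/4})\A^3+C_* ,
\]
where $C_D$ depends only on $M$ and $D$.
\end{proposition}

\begin{proposition}[Incoming virial estimate]\label{prop:in}
We have
\[
\A^3\lesssim\|a\|_{L^6(I)}^3+D^{-1}\A^3+C_* .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:out}--\ref{prop:in}]
We choose first $D$ large and then $\alpha_0$ small, both in terms of $M$. Propositions \ref{prop:FGR} and \ref{prop:in} give $\A^3\le\frac12\A^3+C_*$. Letting $T\to\infty$ we get $e\in L^6(T_0,\infty)$. The local energy
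\begin{equation}\label{eq:loc}
\mathfrak e(t)=\int_0^\infty\la r\ra^{-10}\Big(\mu[v]-\frac{\alpha^2v^2}r+\frac{\alpha^2v^4}{2r^2}\Big)dr
\end{equation}
satisfies $e^2\lesssim\mathfrak e\le C_*e^2$ and $|\mathfrak e'|\le C_*e^2$. Hence $e(t)\to0$, which proves \eqref{eq:main1}.

Let $\mathcal B=\alpha^{-2}(1+\alpha^2H)^{1/2}$ and $\xi(t)=e^{-\im t\mathcal B}(v_t+\im\mathcal Bv)$. Then $\xi'=-\alpha^{-2}e^{-\im t\mathcal B}N(v)$. By Proposition \ref{prop:rad}, $\Pi_kN(v)\in L^2((T_0,\infty),L^2_{3/4})$. By the dual of \eqref{eq:kato} below, $\Pi_k\xi(t)$ converges in $L^2$ for each $k\in\K$. Let $\xi_+$ be the continuous spectral part of a weak limit point of $\xi(t)$, and set
\[
v_+=\mathcal B^{-1}\operatorname{Im}(e^{\im t\mathcal B}\xi_+),\qquad y=v-v_+ .
\]
Then $y(t)\rightharpoonup0$ and $\Pi_ky(t)\to0$ in $H^1$. Therefore
\[
\|y_r\|_{L^2}^2=\la Hy,y\ra+\int\frac{y^2}r\,dr\le2k^2\|y\|_{L^2}^2+o(1).
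\]
Since $k\in\K$ is arbitrary, \eqref{eq:main2} follows.
\end{proof}

\section{Technical lemmas I}

Consider a real solution of
\begin{equation}\label{eq:y}
\alpha^2y_{tt}+\alpha^{-2}y+Hy=F,\qquad y(t,0)=0 .
\end{equation}
We multiply by $\rho y_r+\frac12\rho_ry$, where $\rho(t,0)=0$, by $\alpha^2\beta y$, and by $2\alpha^2\beta y_t$. This gives
\begin{align}
&\iint\Big(\rho_ry_r^2-\frac{\rho y^2}{2r^2}-\alpha^2\rho_ty_ry_t+\frac14(\alpha^2\rho_{rtt}-\rho_{rrr})y^2\Big)=\iint F\Big(\rho y_r+\frac12\rho_ry\Big),\label{V}\\
&\iint\beta\alpha^4y_t^2=\iint\beta\Big(y^2+\alpha^2y_r^2-\frac{\alpha^2y^2}r-\alpha^2Fy\Big)+\frac{\alpha^2}2\iint(\alpha^2\beta_{tt}-\beta_{rr})y^2,\label{Eq}\\
&\frac d{dt}\int\beta\Big(\mu[y]-\frac{\alpha^2y^2}r\Big)=2\alpha^2\int(\beta Fy_t-\beta_ry_ry_t),\label{En}
\end{align}
where $\beta=\beta(r)$ in \eqref{En}. By density these identities hold for finite energy solutions and the weights used below. For $y=v$ and $F=-N(v)$, the right hand side of \eqref{V} equals
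\begin{equation}\label{eq:quartic}
-\iint\Big(\frac{\rho_r}{4r^2}+\frac\rho{2r^3}\Big)v^4 .
\end{equation}

Let $g(x)=\exp(-1/(x-\frac12))$ for $x>\frac12$, and $g(x)=0$ otherwise. For $R\ge4$ set
\begin{equation}\label{eq:rho}
\rho=g\Big(\frac rR\Big)\chi\Big(\frac{t-t_0}{r^{3/2}}\Big),\qquad\Omega_R=\{r\ge R/2,\ |t-t_0|\le2r^{3/2}\}.
\end{equation}
If $f\ge0$, then
\begin{equation}\label{eq:Om}
\iint_{\Omega_R}r^{-2}f\lesssim\int_\R\frac{\|f(t)\|_{L^1}}{(R+|t-t_0|^{2/3})^2}\,dt\lesssim R^{-1/2}\sup_t\|f(t)\|_{L^1}.
\end{equation}
The first step of the next proof uses a weight moving like a power of $t$, as in \cite{LS}.

\begin{lemma}\label{lem:vir}
Let $y$ solve the equation in \eqref{eq:y} for $r>1$, with $\int_1^\infty(\mu[y]+r^4F^2)\,dr$ bounded in time. For the weight \eqref{eq:rho}, as $t_0\to+\infty$,
\[
R\iint\rho\,r^{-2}y_r^2\le C\iint_{\Omega_R}r^{-2}\mu[y]+2\iint F\Big(\rho y_r+\frac12\rho_ry\Big)+o(1),
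\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\theta$ be smooth and nondecreasing, zero near $0$, constant near $\infty$, and with $\theta'\ge1$ on $[1/10,1]$. We apply \eqref{V} with weight $\tilde\rho=\theta(r/t^{2/3})$ on a time interval $[t_1,t_2]$, with $t_1$ large. The boundary terms in time are bounded. Since $|\tilde\rho_t|\le Ct^{-1/3}\tilde\rho_r$, we have
\[
\alpha^2|\tilde\rho_ty_ry_t|\le\tfrac12\tilde\rho_ry_r^2+Ct^{-4/3}\mu[y].
\]
The remaining error terms are $O(t^{-4/3})$ after integration in $r$. Hence $\int_{t_1}^\infty\!\int\tilde\rho_ry_r^2<\infty$.

Now apply \eqref{V} with weight $\rho\chi_{R_1}$, where $R_1=(t_0/20)^{2/3}$. On its support $|t-t_0|\le0.3\,t_0$, and where $\chi_{R_1}'\ne0$ we have $r/t^{2/3}\in[1/10,1]$. By the first step, $\iint\rho|\chi_{R_1}'|y_r^2=o(1)$. The other terms with a derivative of $\chi_{R_1}$ are $O(t_0R_1^{-2})=o(1)$.

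With $g$ and $\chi'$ evaluated as in \eqref{eq:rho}, we have
\[
\rho_r\ge R\rho\,r^{-2}+g|\chi'|r^{-1},\qquad|\rho_t|=g|\chi'|r^{-3/2},\qquad|\rho_{rrr}|+|\rho_{rtt}|\le Cr^{-3}.
\]
So $\alpha^2|\rho_ty_ry_t|\le\frac12\rho_ry_r^2+Cr^{-2}\mu[y]$. This gives the inequality with a factor $\chi_{R_1}$ in the integrals. By \eqref{eq:Om}, removing this factor costs $O(R_1^{-1/2})$.
\end{proof}

The next lemma is a form of the nonrelativistic limit, compare \cite{MNO}. It is set in $\R^3$, with $\Lambda=(1-\alpha^2\Delta)^{1/2}$.

\begin{lemma}\label{lem:NR}
Given $C_0,R>0$ there exist $K_0,\alpha_1>0$ with the following property. Let $\alpha\le\alpha_1$ and $\tau\le1$. Let $U$ be a real radial finite energy solution, supported in $|x|\le2R$, of
\begin{equation}\label{eq:U}
\alpha^2U_{tt}+\alpha^{-2}U-\Delta U=\frac U{|x|}-U^3+f\qquad\text{on }[0,\tau].
\end{equation}
Set $\Psi=U+\im\alpha^2\Lambda^{-1}U_t$ and assume that
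\[
\|\Psi(0)\|_{H^1}^2+\int_0^\tau\|\Lambda^{-1}f\|_{H^1}^2\,dt+\int_0^\tau\!\!\int_0^\infty r^{-1/2}|\partial_r(rU)|^2\,dr\,dt\le C_0 .
\]
Then $\|\Psi(t)\|_{H^1}\le K_0$ on $[0,\tau]$.
\end{lemma}

\begin{proof}
We have $\Psi_t=-\im\alpha^{-2}\Lambda\Psi+\im\Lambda^{-1}(U/|x|-U^3+f)$. Kato and Yajima \cite{KY} proved that
\[
\||x|^{-1}e^{\im t\Delta}h\|_{L^2(\R\times\R^3)}\le C\|h\|_{L^2}.
\]
By Plancherel's theorem in time and the change of variable $E\mapsto\alpha^{-2}(1+\alpha^2E)^{1/2}$, the same bound holds for $\Lambda^{-1}e^{\im t\Lambda/\alpha^2}$, uniformly in $\alpha$.

Let $q(t)=\sup_x|x|U^2\le C\|U\|_{H^1}^2$. By Hardy's inequality, $U/|x|-U^3$ and its gradient, multiplied by $|x|$, have $L^2$ norm at most $C(1+q)\|U\|_{H^1}$. The dual estimate and Gronwall's inequality give
\begin{equation}\label{eq:gron}
\|\Psi(t)\|_{H^1}^2\le CC_0\exp\Big(C\int_0^t(1+q)^2\Big).
\end{equation}

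Fix $K_0$ large and suppose that the claim fails along a sequence $\alpha_n\to0$. Let $\tau_n$ be the first time when $\|\Psi_n\|_{H^1}=K_0$. We can assume $\tau_n\to\tau_\infty$, and $\tau_\infty>0$ by \eqref{eq:gron}. For $\tau'<\tau_\infty$, the functions $\Phi_n=e^{\im t/\alpha_n^2}\Psi_n$ are bounded in $L^\infty([0,\tau'],H^1)$, and $\partial_t\Phi_n$ is bounded in $L^2([0,\tau'],H^{-1})$. So a subsequence converges to some $\Phi$ in $C([0,\tau'],L^4_{\rm loc})$, and locally uniformly for $x\ne0$.

We insert $U_n=\operatorname{Re}(e^{-\im t/\alpha_n^2}\Phi_n)$ in the equation. The oscillating terms tend weakly to $0$. Hence $\Phi$ solves \eqref{NLS} with a forcing term whose squared $L^2_tH^1$ norm is at most $C_0$. Radial solutions in $L^\infty_tH^1$ are unique, by the Kato--Yajima estimate applied to the difference of two of them. So $\Phi$ is the solution obtained by Friedrichs regularization, and it satisfies the mass and energy inequalities. As \eqref{NLS} is defocusing, these give $\sup|x||\Phi|^2\le C_1$, where $C_1$ depends only on $C_0$.

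For $\eta>0$ we have
\[
q_n\le p_n+\sup_{\eta\le|x|\le2R}|x||\Phi_n|^2,\qquad p_n:=\int_0^\eta|\partial_r(rU_n)|^2dr .
\]
Here $p_n\le CK_0^2$ and $\int p_n\,dt\le C_0\eta^{1/2}$. We let $n\to\infty$, then $\eta\to0$ and $\tau'\to\tau_\infty$, and get
\[
\limsup_n\int_0^{\tau_n}(1+q_n)^2\le3+3C_1^2 .
\]
This bound does not depend on $K_0$, so it contradicts \eqref{eq:gron} for $K_0$ large.
\end{proof}

\section{Proof of Proposition \ref{prop:out}}

For $f\ge0$ we set
\[
\av fR=\limsup_{t_0\to+\infty}\int_{|t-t_0|\le R^{3/2}}\int_R^{2R}f\,dr\,dt .
\]
Enlarging the time window by a fixed factor changes this quantity by at most a fixed factor. If $\|f(t)\|_{L^1}$ is bounded, then \eqref{eq:Om} controls the tails uniformly in $t_0$, and so
\begin{equation}\label{eq:dyad}
\limsup_{t_0\to+\infty}\iint_{\Omega_R}r^{-2}f\lesssim\sum_{j\ge-1}(2^jR)^{-2}\av f{2^jR}.
\end{equation}
For $y=v$ and the weight \eqref{eq:rho}, the term \eqref{eq:quartic} is nonpositive. Lemma \ref{lem:vir}, \eqref{eq:Om} and \eqref{eq:mass} then give
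\begin{equation}\label{eq:first}
\av{v_r^2}R\lesssim R^{1/2}\qquad\text{for }R\ge4 .
\end{equation}
Next we consider the regularized derivative
\[
w=Jv_r,\qquad Jf(r)=\int_0^\infty e^{-s}f(r+\alpha s)\,ds .
\]
It satisfies
\begin{equation}\label{eq:w}
v_r=w-\alpha w_r .
\end{equation}

\begin{lemma}\label{lem:ext}
There exists $R_0=R_0(M)$ such that, for $R\ge R_0$,
\[
\av{w_r^2}R+\limsup_{t\to+\infty}\int_R^{2R}v_r^2\,dr\lesssim R^{1/2}.
\]
\end{lemma}

\begin{proof}
The function $w$ solves the equation in \eqref{eq:y} with $F=J\partial_r(v/r-N(v))-w/r$. Let $\tilde Jf(r)=\int_0^\infty e^{-s/2}|f(r+\alpha s)|\,ds$. For $r\ge1$,
\[
|F|\lesssim r^{-2}\tilde J\Theta,\qquad\Theta=\alpha|v_r|+|v|+v^2(|v|+|v_r|).
\]
Since $\alpha v^2\lesssim1$, we have $\alpha^2\Theta\lesssim|v|+|v_r|$.

The operators $J$ and $\tilde J$ are bounded on $L^2((R,\infty),r^{-4}dr)$, uniformly in $R\ge1$. So \eqref{eq:first} and \eqref{eq:w} give $\av{w^2+\alpha^2w_r^2}R\lesssim R^{1/2}$. We also have
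\[
\alpha^2|Fw|\lesssim w^2+r^{-4}\big(\tilde J(|v|+|v_r|)\big)^2 .
\]
Then \eqref{Eq}, with $\beta$ a cutoff adapted to the window defining $\av\cdot R$, yields
\begin{equation}\label{eq:muw}
\av{\mu[w]}R\lesssim R^{1/2}\qquad\text{for }R\ge8 .
\end{equation}

Let $Q\subset(1,\infty)$ be an interval of length $1$, and let $\|\cdot\|_Q$ be the norm of $L^2(Q)$. We have $w=(Jv)_r$ and $\|Jv\|_{L^2}+\|\alpha^2w_r\|_{L^2}\lesssim1$. Interpolation and \eqref{eq:w} give
\[
\|v_r\|_Q^2\lesssim\|w\|_Q^2+\alpha^2\|w_r\|_Q^2\lesssim\|w_r\|_Q+1 .
\]
Since $\|v\|_{L^\infty(Q)}^4\lesssim\|v\|_Q^2(\|v\|_Q^2+\|v_r\|_Q^2)$, it follows that
\[
\int_Q\Theta^2\lesssim\int_Q(w_r^2+\mu[v]).
\]
Summing, the same inequality holds on any half line $(r',\infty)$ with weight $r^{-2}$. The weight $\rho$ in \eqref{eq:rho} is nondecreasing in $r$. So we can integrate in $r'$ against $\rho_r$, and moreover $\tilde J$ is bounded on $L^2(\rho\,r^{-2}dr)$. With $X=\iint\rho\,r^{-2}w_r^2$, and using \eqref{eq:Om}, we obtain
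\begin{equation}\label{eq:F}
\iint\rho\,r^2F^2\lesssim X+R^{-1/2}.
\end{equation}

We now apply Lemma \ref{lem:vir} to $w$. Using $\rho_r\lesssim\rho^{1/2}/r$ and \eqref{eq:dyad}, \eqref{eq:muw}, \eqref{eq:F}, we get
\[
RX\lesssim X+R^{-1/2}+o(1).
\]
For $R$ large in terms of $M$, this gives $X\lesssim R^{-3/2}+o(1)$. Therefore $\av{w_r^2+F^2}R\lesssim R^{1/2}$.

Finally, we use \eqref{En} for $w$, with $\beta=1$ on $[R,2R]$ and supported in $[R/2,4R]$. Averaging over a unit time interval gives $\limsup_t\int_R^{2R}\mu[w]\lesssim R^{1/2}$. By \eqref{eq:w} we have $v_r^2\le2\mu[w]$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:int}
We have
\[
\limsup_{t_0\to+\infty}\int_{|t-t_0|\le2}\int_0^{2R_0}\Big(r^{-1/2}v_r^2+\frac{v^4}{r^2}\Big)dr\,dt\lesssim1 .
\]
\end{lemma}

\begin{proof}
Let $\eta\in(0,1)$ and $\sigma=(r+\eta)^{-1/2}$. We use \eqref{V} and \eqref{eq:quartic} with
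\[
\rho=\big((r+\eta)^{1/2}-\eta^{1/2}\big)\chi_{2R_0}(r)\chi_2(t-t_0)^2 .
\]
The region $r\ge2R_0$ contributes $O(1)$, by Lemma \ref{lem:ext} and \eqref{eq:mass}. On $(0,2R_0)$ we have Hardy's inequality $\int\sigma^5v^2\le\frac{16}9\int\sigma v_r^2$. Up to the factor $\chi_2^2$, it gives
\[
\int\Big(\rho_rv_r^2-\frac14\rho_{rrr}v^2\Big)=\int\Big(\frac12\sigma v_r^2-\frac3{32}\sigma^5v^2\Big)\ge\frac13\int\sigma v_r^2 .
\]
On the same interval, $\int\rho v^2/r^2\lesssim\chi_2^2\|v\|_{L^2}^{1/2}\|v_r\|_{L^2}^{3/2}$ and $\alpha^2|\rho_tv_rv_t|\lesssim\chi_2|v_r|\,\mu[v]^{1/2}$. Both terms are absorbed up to $O(1)$, and the term with $\rho_{rtt}$ is $O(1)$. The quartic term has the good sign and controls $v^4/r^2$. We conclude by letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:out}]
Set $U=\chi_{R_0}v/r$ with $r=|x|$. It solves \eqref{eq:U} with
\[
rf=-2\chi_{R_0}'v_r-\chi_{R_0}''v+(\chi_{R_0}^3-\chi_{R_0})N(v),
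\]
which is supported in $[R_0,2R_0]$. By \eqref{eq:w}, the bound $\|\alpha\Lambda^{-1}\nabla\|\le1$ and Lemma \ref{lem:ext}, for large $t_0$ we have
\[
\int_{|t-t_0|\le2}\big(\|f\|_{L^2}^2+\|\Lambda^{-1}f\|_{H^1}^2\big)dt\lesssim1 .
\]
We multiply \eqref{eq:U} by $\chi(t-t_0)(1-\Lambda^{-2})U$ and integrate. Since $1-\Lambda^{-2}=-\alpha^2\Delta\Lambda^{-2}$ is uniformly bounded on $L^2$ and $L^4$, we get
\[
\int_{t_0-1}^{t_0}\alpha^4\|\nabla\Lambda^{-1}U_t\|_{L^2}^2dt\lesssim\int_{|t-t_0|\le2}\big(\|U\|_{H^1}^2+\|U\|_{L^4}^4+\|f\|_{L^2}^2\big)dt\lesssim1,
\]
where we used Lemma \ref{lem:int}. So there is $t_1\in[t_0-1,t_0]$ with $\|\Psi(t_1)\|_{H^1}\lesssim1$. By Lemma \ref{lem:int} we can apply Lemma \ref{lem:NR} on $[t_1,t_0]$. For small $\alpha$ it gives $\|v(t_0)\|_{H^1(0,R_0)}\lesssim1$.

On $r\ge R_0$ we sum the bounds of Lemma \ref{lem:ext} over dyadic intervals, with weight $1/r$. This is legitimate because $\int_R^\infty r^{-1}v_r^2\lesssim\alpha^{-2}R^{-1}$ for all times.
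\end{proof}

\section{Technical lemmas II}

Let $K\in\{H,H_0\}$. For $y(0)=0$, Hardy's inequality gives
\begin{equation}\label{eq:ell}
\|y/r\|_{H^n_s}\lesssim\|y\|_{H^{n+1}_s},\qquad\|y\|_{H^{2n}_s}\lesssim\sum_{j\le n}\|K^jy\|_{L^2_s},
\end{equation}
where in the second estimate $K^jy$ vanishes at $0$ for $j<n$. If also $\tilde y(0)=0$, then
\begin{equation}\label{eq:form}
|\la Hy,\la r\ra^{2s}\tilde y\ra|\lesssim\|y\|_{H^1_s}\|\tilde y\|_{H^1_s}.
\end{equation}
We call $g$ a \emph{$k$--symbol} if $|g^{(n)}(E)|\le C_n(k^2+|E|)^{-n}$ for all $n\ge0$ and $E\ge-1$.

\begin{lemma}\label{lem:mult}
Let $g$ be a $k$--symbol and $s\in\R$. Then $g(K)$ is bounded on $L^2_s$, and on $\{y\in H^1_s:y(0)=0\}$, with norm $\lesssim1+k^{-C}$. If $g(E)=0$ for $E\ge Ck^2$, the same holds for $(1+k^2)^{-n}K^ng(K)$. For $k\ge1$ and $y(0)=0$ we have
\begin{equation}\label{eq:high}
\|\Pi_ky\|_{L^2_s}\lesssim k^{-1}\|y\|_{H^1_s},\qquad\|\Pi_ky\|_{L^2_s}\lesssim k^{-2}\|\Pi_kHy\|_{L^2_s}.
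\end{equation}
\end{lemma}

\begin{proof}
We use finite speed of propagation, as in \cite{CGT}. The even function $\tilde g(\omega)=g(\omega^2-1)$ satisfies $|\tilde g^{(n)}|\lesssim(1+k^{-2n})\la\omega\ra^{-n}$. So its Fourier transform is $O((1+k^{-2n})|t|^{-n})$ for $|t|\ge1$ and $n\ge2$.

The operators $\cos(t\sqrt{1+K})$ are uniformly bounded on $L^2$ and $H^1_0$, and they propagate with speed $1$. Hence, between smooth cutoffs to unit intervals at distance $d$, the operator $g(K)=\tilde g(\sqrt{1+K})$ has norm $\lesssim(1+k^{-2n})\la d\ra^{1-n}$. Summing gives the first claim. The second claim holds because $(1+k^2)^{-n}E^ng(E)$ is a $k$--symbol.

For \eqref{eq:high}, notice that $k^2/E$ agrees with a $k$--symbol on $[k^2,\infty)$. This gives the second estimate. The first follows from \eqref{eq:form} applied to $H^{-1}\Pi_ky$ and $\Pi_ky$.
\end{proof}

\begin{lemma}\label{lem:sep}
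Let $K_1,K_2\in\{H,H_0\}$. Let $g_+$ and $g_-$ be $k$--symbols supported in $[2k^2,\infty)$ and $(-\infty,k^2]$ respectively. Let $c$ be bounded, with $|c^{(n)}(r)|\le C_nr^{-n}$ for $r\ge1$. Then, for any $s>0$,
\[
\|g_+(K_1)\,c\,g_-(K_2)\|_{L^2_{-s}\to L^2_s}\lesssim(k+k^{-1})^C .
\]
\end{lemma}

\begin{proof}
Let $\mathcal D^\nu$ be the class of operators $c_0+c_1\partial_r$ whose coefficients are smooth, vanish for $r\le1$, and satisfy $|c_i^{(n)}|\lesssim r^{-\nu-n}$. By Lemma \ref{lem:mult} and \eqref{eq:ell}, the estimate holds with $c$ replaced by $\chi_2c$, or by any $L\in\mathcal D^\nu$ with $\nu\ge2s$.

We extend it to all $\nu\ge0$ by descending induction, for all admissible $g_\pm$ at once. If $L\in\mathcal D^\nu$, then $K_1L-LK_2=L'+L''K_2$ with $L',L''\in\mathcal D^{\nu+1}$. Set $g_\pm^\tau(E)=e^{\mp\tau(E-3k^2/2)}g_\pm(E)$. Differentiating $g_+^\tau(K_1)Lg_-^\tau(K_2)$ in $\tau$ gives
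\[
g_+(K_1)Lg_-(K_2)=\int_0^\infty g_+^\tau(K_1)(L'+L''K_2)g_-^\tau(K_2)\,d\tau .
\]
The functions $e^{\tau k^2/4}g_\pm^\tau$ are $k$--symbols uniformly in $\tau$. So each step of the induction costs a factor $\lesssim1+k^{-2}$. Since $(1-\chi_2)c\in\mathcal D^0$, the proof is complete.
\end{proof}

The next lemma shows that the radiating part of $N(b_k)$ is localized, even though the bound states are not uniformly localized. It replaces the construction of the refined profile in \cite{CMS}.

\begin{lemma}\label{lem:G}
Let $G_k=\Pi_{32k}N(b_k)$. For any $s$ and $n$ we have
\[
\|G_k\|_{L^2_s}\lesssim(k+k^{-1})^Ce^3,\qquad\|G_k\|_{H^n_s}+\|HG_k\|_{H^n_s}\lesssim_ke^3 .
\]
Moreover $(HG_k)(t,0)=2(\partial_rb_k(t,0))^3$.
\end{lemma}

\begin{proof}
In the proof of the first estimate we omit powers of $k+k^{-1}$. Let $y=\chi(H_0/4k^2)b_k$. By Lemmas \ref{lem:mult} and \ref{lem:sep}, for any $s$,
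\[
\|b_k\|_{H^1_{-5}}+\|y\|_{H^1_{-5}}\lesssim e,\qquad\|b_k-y\|_{L^2_s}\lesssim e .
\]
Hence $N(b_k)=(1-\chi)r^{-2}y^3+O_{L^2_s}(e^3)$.

The odd extension of $y$ has Fourier support in $[-\sqrt8k,\sqrt8k]$. Therefore $y^3=\chi(H_0/72k^2)y^3$. Also $\|y^3\|_{L^2_{-15}}\lesssim e^3$. Lemma \ref{lem:sep}, with $12k$ in place of $k$, now gives the first estimate.

By \eqref{eq:ell}, $b_k$ and $b_k/r$ have norm $\lesssim_ke$ in every $H^n_{-5}$. So $N(b_k)$, $P_{32k}N(b_k)$ and $G_k$ have norm $\lesssim_ke^3$ in every $H^n_{-15}$. Interpolation with the first estimate gives the second.

Finally, $HP_{32k}N(b_k)$ vanishes at $r=0$. The value of $HN(b_k)$ at $r=0$ is given by the following identity. If $y_i=rY_i$, then
\begin{equation}\label{eq:cusp}
H\Big(\frac{y_1y_2y_3}{r^2}\Big)=2Y_1Y_2Y_3+\sum_{\rm cyclic}\big((Hy_1)Y_2Y_3-2rY_1Y_2'Y_3'\big).
\end{equation}
It follows from $rY_i''+2Y_i'=-Y_i-Hy_i$. We apply it with $y_i=b_k$ and use $(Hb_k)(t,0)=0$.
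\end{proof}

\begin{lemma}\label{lem:smooth}
Let $y$ solve \eqref{eq:y} on $I$, with $y$ and $F$ in the range of $1_{[k^2,\infty)}(H)$. Then
\[
\sup_r\big(\|y_r(\cdot,r)\|_I+k\|y(\cdot,r)\|_I\big)\lesssim(1+k^{-C})\big(\|F\|_\Y+C_\alpha\|(y,y_t)(T_0)\|_{H^1\times L^2}\big).
\]
Moreover, for $h$ in the same range,
\begin{equation}\label{eq:kato}
\|e^{\im t\mathcal B}h\|_{L^2(\R,L^2_{-3/4})}\le C_{\alpha,k}\|h\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $F=0$. We expand in the functions $\psi_\kappa$ and use Plancherel's theorem in the time frequency $\omega=\alpha^{-2}(1+\alpha^2\kappa^2)^{1/2}$. The measure in \eqref{eq:exp} has density at most $C_\alpha\la\kappa\ra^2$ with respect to $d\omega$. So \eqref{eq:psi} gives the first estimate, and also \eqref{eq:kato}.

Now suppose that the data vanish. By the Laplace transform in time, it suffices to prove that $y=(H-z)^{-1}F$ satisfies
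\begin{equation}\label{eq:res}
\|y'\|_{L^\infty}+k\|y\|_{L^\infty}\lesssim(1+k^{-C})\|F\|_{L^2_{3/4}}\qquad\text{for all }z=E+\im\eta,\ \eta\ne0 .
\end{equation}
If $E<k^2/2$ or $|\eta|>E$, the spectral theorem gives $\|Hy\|_{L^2}+k^2\|y\|_{L^2}\lesssim\|F\|_{L^2}$. Then \eqref{eq:res} follows by interpolation.

Otherwise, set
\[
V=\min(1,1/r),\qquad W=(r-1-\log r)1_{r<1},\qquad p=y'-Wy .
\]
Since $W'=V-1/r$, we have $p'=-(E+V+W^2)y-Wp-\im\eta y-F$. So $\mathcal F=|p|^2+(E+V)|y|^2$ satisfies
\[
|\mathcal F'|\le\Big(2W+W^2+\frac{|V'|}{E+V}\Big)\mathcal F+2|p|\,|\im\eta y+F| .
\]
Let $\Sigma^2=\sup\mathcal F$. As $\mathcal F\to0$ at infinity, Gronwall's inequality gives
\[
\Sigma^2\lesssim(1+E^{-1})\big(|\eta|\,\|y\|_{L^2}\|p\|_{L^2}+\Sigma\|F\|_{L^1}\big).
\]
We pair the equation with $\bar y$ and take imaginary and real parts. Using $|\eta|\le E$, this gives
\[
|\eta|\,\|y\|_{L^2}^2\le\|F\|_{L^1}\Sigma E^{-1/2},\qquad|\eta|\,\|p\|_{L^2}^2\lesssim(1+E)\|F\|_{L^1}\Sigma E^{-1/2}.
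\]
Hence $\Sigma\lesssim(1+E^{-1})^{3/2}\|F\|_{L^1}$. Finally $|y|\le\Sigma E^{-1/2}$, and $y'=p+Wy$ with $y(0)=0$ implies $|y|\lesssim r\Sigma$ and $|y'|\lesssim\Sigma$. This proves \eqref{eq:res}.
\end{proof}

\section{Proof of Proposition \ref{prop:rad}}

Lemma \ref{lem:smooth} applied to $\zeta_k$ gives
\begin{equation}\label{eq:zeta}
\|\partial_r\zeta_k(\cdot,r)\|_I+\frac{\|\zeta_k(\cdot,r)\|_I}{\min(r,1/k)}\lesssim(1+k^{-C})(S(k)+C_*),
\end{equation}
where $C_*$ does not depend on $k$. The bounds \eqref{eq:sup} hold also for $b_k$, uniformly in $k$. For $k\ge1$ this follows from Lemma \ref{lem:mult}, and for $k\le1$ from $\|b_k\|_{H^1}\lesssim\|v\|_{L^2}$. Hence
\begin{equation}\label{eq:diff}
|N(v)-N(b_k)|\lesssim\min(r^{-1},r^{-3/2})|\zeta_k| .
\end{equation}
In particular,
\begin{equation}\label{eq:diff2}
\|N(v)-N(b_k)\|_\Y\lesssim k^{-1/2}(S(k)+C_*)\qquad\text{for }k\ge1 .
\end{equation}
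By Lemma \ref{lem:mult}, $S(k')\lesssim S(k)$ if $k'\ge\max(1,2k)$.

\begin{proof}[Proof of Proposition \ref{prop:rad} for $k\le1$]
Let $R\ge1$. By Lemmas \ref{lem:mult} and \ref{lem:G},
\[
S(k)\lesssim k^{-C}\big(\A^3+\|N(v)-N(b_{k/32})\|_\Y\big).
\]
By \eqref{eq:zeta} and \eqref{eq:diff}, the region $r\ge R$ contributes $\lesssim k^{-C}R^{-1/4}(S(k/32)+C_*)$ to the last norm. For $r\le R$ we add and subtract $N(b_R)$. We bound $N(v)-N(b_R)$ by \eqref{eq:diff2}. Both $N(b_R)$ and $N(b_{k/32})$ have $L^2(0,R)$ norm $\lesssim(R/k)^Ce^3$. Thus
\[
S(k)\lesssim(R/k)^C\A^3+k^{-C}R^{-1/4}(S(k/32)+C_*).
\]
We take $R=Qk^{-4C}$, where $Q\ge1$. This gives
\[
S(k)\le C_Qk^{-C_1}\A^3+C_2Q^{-1/4}(S(k/32)+C_*),
\]
with $C_1$ and $C_2$ independent of $Q$. Enlarging $C_1$, we also have $S(k)\lesssim k^{-C_1}|I|^{1/2}$. We choose $Q$ so that $C_2Q^{-1/4}\le32^{-C_1}/2$ and iterate. The remainder tends to $0$, and the claim follows.
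\end{proof}

For high frequencies we use the telescopic sum
\begin{equation}\label{eq:tel}
N(b_k)-N(b_{k'})=\sum_{\kappa\in\K,\ k'\le\kappa<k}T_\kappa,\qquad T_\kappa=N(b_{32\kappa})-N(b_\kappa),
\end{equation}
where $k'\le k$ are in $\K$.

\begin{lemma}\label{lem:T}
Let $\kappa\ge1$, $Z_\kappa=HT_\kappa$ and $n_\kappa(r)=\min(\kappa,r^{-1},r^{-3/2})$. Then
\[
\kappa\|Z_\kappa(\cdot,r)\|_I+\|\partial_rZ_\kappa(\cdot,r)\|_I\lesssim\kappa^2n_\kappa(r)(S(\kappa)+C_*).
\]
\end{lemma}

\begin{proof}
The function $T_\kappa$ is a sum of three terms $y_1y_2y_3/r^2$, with $y_1=P_{32\kappa}\zeta_\kappa$ and $y_2,y_3\in\{b_\kappa,b_{32\kappa}\}$. For fixed $r$ we measure $y_1$ in $L^2(I)$ and $y_2,y_3$ in $L^\infty(I)$, and we denote these norms by $|\cdot|$. Set
\[
m=\min(\kappa,1/r),\quad h_1=\kappa^{-1}(S(\kappa)+C_*),\quad h_2=h_3=\min\big((r+1/\kappa)^{1/2},\la r\ra^{1/4}\big).
\]
We claim that, for $n=0,1$,
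\begin{equation}\label{eq:yi}
|H^ny_i|\lesssim\kappa^{2n}rmh_i,\qquad|\partial_rH^ny_i|\lesssim\kappa^{2n+1}h_i .
\end{equation}
For $i=1$ this follows from Lemmas \ref{lem:smooth} and \ref{lem:mult}. For $i=2,3$ put $y=\kappa^{-2n}H^ny_i$. By \eqref{eq:mass}, \eqref{eq:sup}, \eqref{eq:form} and Lemma \ref{lem:mult},
\[
\|y\|_{L^2}+\|y\|_{H^1_{-1/2}}\lesssim1,\qquad\|y''\|_{L^2_{-1/2}}\lesssim\kappa,\qquad\|y''\|_{L^2}\lesssim\kappa^2 .
\]
For $r\le1$ these give $|y'|\lesssim\kappa^{1/2}$ and $|y|\lesssim\min(\kappa^{1/2}r,r^{1/2})$. For $r\ge1$ they give $|y|\lesssim r^{1/4}$ and $|y'|\lesssim\kappa r^{1/4}$. This proves \eqref{eq:yi}.

Let $Y_i=y_i/r$. We have $Y_i'=(y_i'-Y_i)/r$, which we use for $r\ge1/\kappa$, and $(r^2Y_i')'=-r(Y_i+Hy_i)$, which we use for $r\le1/\kappa$. We obtain
\[
|Y_i|\lesssim mh_i,\qquad|Y_i'|\lesssim\kappa mh_i,\qquad|rY_i''|\lesssim\kappa^2h_i .
\]
We insert these bounds in \eqref{eq:cusp} and in its derivative. Since $m\le\kappa$ and $rm\le1$, we get
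\[
\kappa|Z_\kappa|+|\partial_rZ_\kappa|\lesssim\kappa^3m^2h_1h_2h_3 .
\]
The lemma follows from $m^2h_2h_3\lesssim n_\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rad} for $k\ge1$]
Let $Z$ be a function which need not vanish at $r=0$. We split $Z=\chi(kr)Z+(1-\chi(kr))Z$ and apply the first estimate in \eqref{eq:high} to the second term. This gives
\[
\|\Pi_kZ\|_\Y\lesssim k^{-1/2}\sup_{r\le2/k}\|Z(\cdot,r)\|_I+k^{-1}\big(\|Z\|_\Y+\|Z_r\|_\Y\big).
\]
We apply this to $Z_\kappa$ and to $HG_1$, and we use the second estimate in \eqref{eq:high}. Since $\|n_\kappa\|_{L^2_{3/4}}\lesssim\kappa^{1/2}$, for $1\le\kappa<k$ and $k\ge32^2$ we get
\[
\|\Pi_kT_\kappa\|_\Y\lesssim k^{-5/2}\kappa^2(S(\kappa)+C_*),\qquad\|\Pi_kN(b_1)\|_\Y=\|\Pi_kG_1\|_\Y\lesssim k^{-5/2}\A^3 .
\]
Let $\Sigma_k=\A^3+\sum_{\kappa\in\K,\,1\le\kappa\le k}\kappa^2S(\kappa)$. By \eqref{eq:tel} and \eqref{eq:diff2},
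\[
S(k)\lesssim k^{-5/2}\Sigma_{k/32}+k^{-1/2}S(k)+C_* .
\]
For $k$ large in terms of $M$ we absorb the second term. Then $\Sigma_k\le(1+Ck^{-1/2})\Sigma_{k/32}+C_*$. The finitely many remaining $k$ satisfy $S(k)\lesssim S(1)\lesssim\A^3+C_*$. As $\prod_{k\in\K,\,k\ge1}(1+Ck^{-1/2})$ converges, we have $\Sigma_k\lesssim\A^3+C_*$, and the claim follows.
\end{proof}

\section{Proof of Proposition \ref{prop:FGR}: the Fermi Golden Rule}

Let $\theta\in C_c^\infty(I,[0,1])$ be equal to $1$ on $[T_0+1,T-1]$, with $|\theta'|\le2$. We write $\hat f(\omega)=\int e^{-\im\omega t}\theta(t)f(t)\,dt$. We consider frequencies around the third harmonic,
\[
\omega\in\Gamma=[2\alpha^{-2},4\alpha^{-2}],\qquad k=k(\omega)=(\alpha^2\omega^2-\alpha^{-2})^{1/2}\in[\sqrt3/\alpha,\sqrt{15}/\alpha].
\]
We assume $\alpha\le1/(64D)$, and we write $\Pi=\Pi_{32D}$ and $\zeta=\Pi v$. Then $\la\Pi Y,\psi_k\ra=\la Y,\psi_k\ra$ for $Y\in L^2_{3/4}$.

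\begin{lemma}\label{lem:FGR1}
We have $\|\la\widehat{\Pi N(v)},\psi_k\ra\|_{L^2(\Gamma)}\le C_*$.
\end{lemma}

\begin{proof}
Following \cite{KM,CMS}, we consider the functional
\[
\mathcal J_{\rm FGR}(t,\omega)=\alpha^2e^{-\im\omega t}\la\zeta_t+\im\omega\zeta,\chi_A\psi_k\ra .
\]
By \eqref{eq:exp}, $\|\mathcal J_{\rm FGR}(t,\cdot)\|_{L^2(\Gamma)}\le C_*$, uniformly in $t$ and $A$. By \eqref{eq:v},
\[
\partial_t\mathcal J_{\rm FGR}=-e^{-\im\omega t}\big(\la\Pi N(v),\chi_A\psi_k\ra+\la\zeta,[H,\chi_A]\psi_k\ra\big).
\]
By \eqref{eq:psi}, $\|[H,\chi_A]\psi_k\|_{L^2}\lesssim A^{-1/2}$. We multiply by $\theta$, integrate by parts in time, and let $A\to\infty$ with $T$ fixed.
\end{proof}

The next lemma takes the place of the FGR hypothesis.

\begin{lemma}\label{lem:FGR2}
We have
\[
\big\|k^4\la\widehat{\Pi N(v)},\psi_k\ra-2\widehat{a^3}\big\|_{L^2(\Gamma)}\lesssim(D^{-1/4}+C_D\alpha^{1/4})\A^3+C_* .
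\]
\end{lemma}

\begin{proof}
Let $Y(0)=0$ and $Z=HY$, with $Y$ and $Z$ decaying at infinity. Integration by parts gives
\begin{equation}\label{eq:ibp}
k^4\la Y,\psi_k\ra=Z(0)+\int_0^\infty\Big(Z'\psi_k'-\frac{Z\psi_k}r\Big)dr .
\end{equation}
Choose $k_0\in\K$ with $1\le\alpha k_0<32$. By \eqref{eq:tel}, in the pairing with $\psi_k$ we can replace $\Pi N(v)$ by
\[
G_D+\sum_{\kappa\in\K,\ D\le\kappa<k_0}T_\kappa+\big(N(v)-N(b_{k_0})\big).
\]
For $Y=G_D$ we have $Z(0)=2a^3$, by Lemma \ref{lem:G}. Also $\int Z'\psi_k'=-\int Z''\psi_k$. So Lemma \ref{lem:G} and \eqref{eq:psi} bound the $L^2(\Gamma)$ contribution of the integral in \eqref{eq:ibp} by $C_D\alpha^{1/2}\A^3$. Here and below we first bound $\psi_k$ and $\psi_k'$ uniformly in $\omega\in\Gamma$, and then use Minkowski's inequality in $r$ and Plancherel's theorem in $t$.

For $Y=T_\kappa$, formula \eqref{eq:ibp}, Lemma \ref{lem:T} and Proposition \ref{prop:rad} give a contribution
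\[
\lesssim\kappa^2(1+\log\kappa)(S(\kappa)+C_*)\lesssim\kappa^{-1/4}\A^3+C_* .
\]
The sum over $\kappa\ge D$ is $\lesssim D^{-1/4}\A^3+C_*$.

Finally, by \eqref{eq:psi}, \eqref{eq:zeta} and \eqref{eq:diff}, the last term contributes
\[
\lesssim\alpha^{-4}(S(k_0)+C_*)\int_0^\infty\min(r^{-1},r^{-3/2})\min(r,\alpha)^2\,dr\lesssim\alpha^{1/2}|\log\alpha|\,\A^3+C_* .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:FGR}]
By Lemma \ref{lem:mult}, the functional $y\mapsto\partial_r(P_Dy)(0)$ is bounded on every $L^2_{-s}$. So it equals $\la y,\varphi\ra$ for some $\varphi$ in every $L^2_s$. Since $\varphi=P_{32D}\varphi$, it belongs to every $H^2_s$ and vanishes at $0$. By \eqref{eq:sup}, $|N(v)|\lesssim|v|/r$. Hence
\[
|\alpha^4a_{tt}+a|=\alpha^2|\la v,H\varphi\ra+\la N(v),\varphi\ra|\le C_D\alpha^2e .
\]
Therefore $z=e^{-\im t/\alpha^2}(a-\im\alpha^2a_t)$ satisfies $|z|+|z_t|\le C_De$, and $a=\operatorname{Re}(e^{\im t/\alpha^2}z)$. We expand
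\[
a^3=\sum_{n=\pm1,\pm3}e^{\im nt/\alpha^2}p_n,\qquad p_3=z^3/8,\qquad|p_n|+|\partial_tp_n|\le C_De^3 .
\]
Outside the set $|\omega-n\alpha^{-2}|<\alpha^{-2}$, the transform of the $n$th term has $L^2$ norm at most $C_D\alpha^2\A^3$. Thus
\[
\|\theta z^3\|_I\lesssim\|\widehat{a^3}\|_{L^2(\Gamma)}+C_D\alpha^2\A^3 .
\]
Since $\|a\|_{L^6(I)}^3\le\|\theta z^3\|_I+C_*$, we conclude by Lemmas \ref{lem:FGR1} and \ref{lem:FGR2}.
\end{proof}

\section{Proof of Proposition \ref{prop:in}}

For small $\eta>0$ we set $\mathcal O_\eta(t)=\eta^{-1}\int_0^{2\eta}v_r^2\,dr$.

\begin{lemma}\label{lem:in}
For $t_0\in I$, with an implicit constant independent of $\eta$,
\[
e(t_0)^2\lesssim\int_I\la t-t_0\ra^{-2}\mathcal O_\eta(t)\,dt+C_*\la\operatorname{dist}(t_0,\partial I)\ra^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be small and $B$ large, both in terms of $M$, and let $\eta<\nu$. We set
\[
\hat r=r+\nu,\qquad m=\big(B^4+r^4+(t-t_0)^2\big)^{-1},\qquad\rho=\hat r^{-4}m,\qquad\sigma=-\rho_r .
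\]
Then $\sigma=4\hat r^{-5}m(1+\hat rr^3m)$, so that $4\rho/\hat r\le\sigma\lesssim\rho/\hat r$. Also $|\partial_t^i\partial_r^jm|\lesssim m(B+r)^{-2i-j}$. We will estimate
\[
X=\iint\rho\Big(\frac{v_r^2}{\hat r}+\frac{v^2}{r^2}\Big).
\]
We apply \eqref{V} and \eqref{eq:quartic} with weight $(1-\chi_\eta)\rho$. Denote by $\mathcal R$ the right hand side in the statement of the lemma. By Hardy's inequality and \eqref{eq:sup}, the terms with a derivative of $\chi_\eta$ are $O(\mathcal R)$. So is the cost of removing $1-\chi_\eta$ from the terms on the left below. For $t\notin I$ we simply use that the energy is bounded. We obtain
\begin{align*}
\iint\Big(\sigma v_r^2-\frac14\sigma_{rr}v^2+\frac{\rho v^2}{2r^2}\Big)
&\le\iint\big(\alpha^2|\rho_tv_rv_t|+|\sigma_{tt}|v^2\big)\\
&\quad+\int_I\!\int\Big(\frac\rho{2r^3}-\frac\sigma{4r^2}\Big)_+v^4+C_{\nu,B}\mathcal R .
\end{align*}

We first bound the left hand side from below. We have
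\[
(\log\sigma)_r=-5\hat r^{-1}+O((B+r)^{-1}),\qquad(\log\sigma)_{rr}=5\hat r^{-2}+O((B+r)^{-2}).
\]
Up to errors $O(\sigma\hat r^{-1}B^{-1})$, it follows that
\[
\sigma^{1/2}(\sigma^{1/2})_{rr}=\frac{35}4\sigma\hat r^{-2},\qquad\frac14\sigma_{rr}=\frac{30}4\sigma\hat r^{-2}.
\]
Since $v(t,0)=0$, we have $\int\sigma v_r^2\ge\int\sigma^{1/2}(\sigma^{1/2})_{rr}v^2$. Hence
\[
\int\Big(\frac67\sigma v_r^2-\frac14\sigma_{rr}v^2\Big)\ge-CB^{-1}\int\frac{\rho v^2}{r^2}.
\]
For $B$ large the left hand side is therefore $\gtrsim X$.

The coefficient of the quartic term vanishes for $r\ge\nu$. By \eqref{eq:sup} and Hardy's inequality on $(0,\nu)$, this term is $\lesssim\nu X$.

By \eqref{Eq} with $\beta=\rho\la r\ra^{-2}$, and since $\alpha^2v^2\lesssim r$ for all times,
\[
\iint\rho\la r\ra^{-2}\alpha^4v_t^2\lesssim X .
\]
As $|\rho_t|\lesssim\rho(B+r)^{-2}$ and $|\sigma_{tt}|\lesssim\sigma(B+r)^{-4}$, the first integral on the right is $\lesssim B^{-1/2}X$.

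The implicit constants in these bounds do not depend on $\nu$ or $B$. Fixing $\nu$ and $B$, we get $X\lesssim\mathcal R$. In particular,
\[
\int_{|t-t_0|\le1}\int\la r\ra^{-10}(\mu[v]+v_r^2)\,dr\,dt\lesssim\mathcal R .
\]
The local energy \eqref{eq:loc} satisfies $\mathfrak e+|\mathfrak e'|\lesssim\int\la r\ra^{-10}(\mu[v]+v_r^2)\,dr$. Thus $e(t_0)^2\lesssim\mathfrak e(t_0)\lesssim\mathcal R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:in}]
For $r\le2\eta$ we have $|\partial_rb_D-a|\le C_D\eta^{1/2}e$. We choose $\eta=\eta(M,D)$ so small that
\[
\mathcal O_\eta\lesssim a^2+D^{-1}e^2+f,\qquad f:=\eta^{-1}\int_0^{2\eta}|\partial_r\zeta_D|^2\,dr .
\]
By \eqref{eq:zeta} and Proposition \ref{prop:rad}, $\|f\|_{L^1(I)}\lesssim D^{-5}\A^6+C_*$. Let $k_*(t)=\la t\ra^{-2}$. Since $e\lesssim1$, Lemma \ref{lem:in} gives on $I$
\[
e^2\lesssim k_**\big(1_I(a^2+D^{-1}e^2)\big)+\min\big(1,k_**(1_If)\big)+C_*\la\operatorname{dist}(\cdot,\partial I)\ra^{-1}.
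\]
We take the third power and integrate over $I$. By Young's inequality and $\min(1,x)^3\le x$,
\[
\A^6\lesssim\|a\|_{L^6(I)}^6+D^{-3}\A^6+C_* .
\]
This proves the proposition, and completes the proof of Theorem \ref{thm:main}.
\end{proof}

\end{document}
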